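# Pin(2) symmetry, Heegaard genus and hyperbolic volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the graded vector space $\widehat{HF}(Y,\mathfrak s)$ of a spin rational homology sphere gives a lower bound for the Heegaard genus of $Y$, and for its volume when $Y$ is hyperbolic. These bounds are arbitrarily large on hyperbolic manifolds with cyclic first homology. The proof uses the conjugation symmetry of the monopole equations.

## Introduction

This paper does two things. It proves that a Heegaard splitting of small genus constrains the gradings in Heegaard Floer homology, and it constructs manifolds which violate the constraint for any prescribed genus.

The constraint comes from the symmetry behind the work of Manolescu [Man2] and F. Lin [Lin1] on triangulations. For a spin structure, the monopole equations are invariant under the quaternion $j$. Roughly speaking, we show that $j$ pairs off all but one of the generators of $\widehat{HF}$, and that the degrees of two partners differ by at most about twice the Heegaard genus.

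**Heegaard genus and volume.** Heegaard Floer homology is built from a Heegaard splitting, and it is natural to ask whether it knows more about the genus than $H_1$ does. A companion problem is to relate it to hyperbolic geometry (see [LL]). The usual measures of its size cannot answer the first question: the rank, the correction term and the order of the $U$-torsion are all unbounded on Brieskorn spheres, which have genus two.

The closest earlier results are the following.

- Lin [Lin2] bounds monopole invariants of hyperbolic homology spheres by geometric data. Besides the volume, these include the injectivity radius and a spectral gap.
- In instanton theory, Daemi and Miller Eismeier [DME] bound the Dehn surgery number, hence the genus.
- Mares, Nozaki and Taniguchi [MNT] show that graph homology spheres do not generate the homology cobordism group.
- Hanselman, Kutluhan and Lidman [HKL] use the Pin(2) symmetry to restrict Heegaard Floer groups of very small rank.

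To our knowledge, the only lower bounds for genus or volume previously available from Heegaard Floer homology and taking arbitrarily large values are those given by $H_1$.

We work over $\mathbb F=\mathbb Z/2$. Given a finite dimensional graded vector space and an integer $\ell\ge1$, list in order the degrees in which the space is non-zero. Cut the list wherever two consecutive entries differ by at least $\ell$. We call the resulting blocks *$\ell$-clusters*, and call a cluster *odd* if its total dimension is odd. For a rational homology sphere $Y$ with a spin structure $\mathfrak s$, set
$$\operatorname{gap}(Y,\mathfrak s)=\max\{\ell \mid \widehat{HF}(Y,\mathfrak s)\text{ has at least two odd }\ell\text{-clusters}\},$$
or $0$ if there is no such $\ell$.

**Theorem A.** *If every prime summand of $Y$ has Heegaard genus at most $g$, then*
$$\operatorname{gap}(Y,\mathfrak s)\le 2g+2 .$$
*Furthermore, there is a universal constant $C$ such that $\operatorname{gap}(Y,\mathfrak s)\le C\operatorname{vol}(Y)$ whenever $Y$ is hyperbolic.*

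**Theorem B.** *For every $\ell$ there is a hyperbolic spin rational homology sphere $(Y,\mathfrak s)$ with $H_1(Y;\mathbb Z)$ cyclic and $\operatorname{gap}(Y,\mathfrak s)\ge\ell$.*

In particular, manifolds of bounded genus do not realize all the graded groups $\widehat{HF}(Y,\mathfrak s)$ of spin rational homology spheres, even if connected sums are allowed. The same holds for hyperbolic manifolds of bounded volume. We do not know whether the examples can be taken to be integral homology spheres.

**An overview of the argument.** The group $\widehat{HF}(Y,\mathfrak s)$ is the homology of a spectrum $X$ on which $j$ acts. Let $\tilde{\mathbb R}$ be the line on which $j$ acts by $-1$, and let $a:S^0\to S^{\tilde{\mathbb R}}$ be the inclusion. Theorem A rests on three facts:

1. the product cobordism induces an equivalence of $X$;
2. surgery on a loop multiplies the invariant of a spin four-manifold by $a$;
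3. a genus $g$ splitting gives a four-manifold obtained from $(Y\times I)\#(Y\times I)$ by $g$ such surgeries in two ways, which pair the four boundary components differently.

Hence the exchange of factors on $X\wedge X$ becomes trivial after multiplication by $a^g$. In the ring $\mathbb F[[V]][Q]/(Q^3)$ of [Lin1], the class $a$ is $Q$, so this says nothing there when $g\ge3$. In $K$-theory, however, $a$ is not nilpotent, as in [Fur] and [Man3]. We use a truncation of connective $K$-theory which is long enough to detect $a^g$ and short enough to separate the clusters.

**Plan of the work.** Chapter 1 reviews Floer spectra and derives the surgery formula. Chapter 2 treats the product cobordism and Heegaard splittings. Chapter 3 computes the examples and is independent of the first two. Chapter 4 proves the theorems.

## Chapter 1. Basic setup

This chapter collects what we need from [Man1], [Man2], [Kha] and [KLS2].

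### 1.1. Floer spectra and relative invariants

Fix a metric on a spin rational homology sphere $(Y,\mathfrak s)$, and use the spin connection as base point. Let $V$ be the $L^2_k$ completion of $i\ker d^*\oplus\Gamma(S)$, with $k$ large. Write
$$\rho^{-1}(\phi\phi^*)_0=\tau(\phi)+d\zeta(\phi),$$
with $\tau$ coclosed and $\zeta$ of mean zero. In Coulomb gauge the monopole flow is $\dot y+(l+c)y=0$, where
$$l(b,\phi)=(*db,D\phi),\qquad c(b,\phi)=\big(\tau(\phi),\ \rho(b)\phi+\zeta(\phi)\phi\big).$$
Let $V^\mu$ be the sum of the eigenspaces of $l$ with eigenvalue in $[-\mu,\mu]$, and let $p^\mu$ be the projection onto it. The *approximate flow* on $V^\mu$ is generated by $-(l+p^\mu c)$.

We use the following compactness property ([Man1], [LM]).

**(C)** There is $R_0$ such that all bounded complete trajectories lie in the open ball $B(R_0)$. For $R\geq R_0$ and $\mu$ large, so do all complete approximate trajectories contained in $B(2R)$. By bootstrapping, both kinds are bounded in each $C^m([t,t+1]\times Y)$, independently of $t$, $R$ and $\mu$.

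The Conley index of $B(2R)\cap V^\mu$, desuspended by the negative eigenspaces, is a finite Pin(2)-spectrum $X(Y,\mathfrak s)$. We omit the formal suspension by a rational multiple of $\mathbb H$, which only shifts gradings and cancels between $Y$ and $-Y$.

We retain only the action of $G=\langle j\rangle\cong\mathbb Z/4$, in the Borel sense. Thus an *equivalence* is an equivariant map which is an equivalence of underlying spectra.

**Theorem 1.1** ([LM], [KLT]). *There is an isomorphism of relatively graded vector spaces $H_*(X(Y,\mathfrak s);\mathbb F)\cong\widehat{HF}(Y,\mathfrak s)$.*

Call a pair $K_2\subset K_1$ of compact subsets of an isolating neighborhood $A$ *admissible* if no forward orbit from $K_2$ stays in $A$, and every forward orbit from $K_1$ which stays in $A$ avoids $\partial A$. Such a pair is contained in an index pair. The resulting map from $K_1/K_2$ to the Conley index is well defined up to homotopy, and is compatible with inclusions of admissible pairs ([Man1, Theorem 4], [Kha, Appendix]).

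Let $W$ be a compact connected spin four-manifold with $b_1(W)=0$, whose boundary components $Y_i$ are rational homology spheres. Its *double Coulomb slice* $\mathcal C$ consists of the $L^2_{k+1/2}$ configurations whose one-form is coclosed, restricts to a coclosed form on the boundary, and has zero flux through each $Y_i$. Write
$$F=L+Q:\mathcal C\to\mathcal U$$
for the Seiberg–Witten map, with values in $L^2_{k-1/2}$, and $r$ for restriction to the boundary.

Given a finite dimensional $U\subset\mathcal U$, put $U'=(L,\Pi^\mu r)^{-1}(U\times V^\mu)$. Here $V^\mu$ refers to $\partial W$, and $\Pi^\mu$ projects to the eigenvalues at most $\mu$. Consider the images under $p^\mu r$ of
$$\{x\in U'\mid \|x\|\le R',\ \|\mathrm{pr}_UF(x)\|\le\varepsilon\}$$
and of its subset $\|x\|=R'$. These form an admissible pair if first $R'$, then $R$, and then $U$, $\mu$, $1/\varepsilon$ are large. The map $x\mapsto(\mathrm{pr}_UF(x),p^\mu r(x))$ then defines the relative Bauer–Furuta invariant ([Man1], [Kha]). In our cases the signature is zero, and the invariant has the form
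$$BF(W):S^0\to S^{b^+(W)\tilde{\mathbb R}}\wedge\bigwedge_iX(Y_i).$$

Besides the elliptic theory of the Fredholm operator $(L,\Pi^\mu r)$, the proof of admissibility uses two properties of $F$:

- **(i)** $Q$ is a continuous polynomial map $L^2_s\to L^2_s$ for $s=k\pm\frac12$;
- **(ii)** the zeros of $F$ whose boundary values begin bounded half-trajectories are uniformly bounded, together with these half-trajectories.

Consequently the stable class is unchanged by a homotopy of $Q$ along which (i) and (ii) hold uniformly.

### 1.2. Connected sums and surgery on loops

We use the gluing theorem of Khandhawit, J. Lin and Sasahira. Suspensions by representation spheres are suppressed in this section.

**Theorem 1.2** ([KLS2, Corollary 6.2]). *Let $W$ be as above, and write $W=W_0\cup_MW_1$ with $W_0$, $W_1$ and $M$ connected. Suppose that $H^1(W_0;\mathbb R)\to H^1(M;\mathbb R)$ is zero. Then $BF(W)$ is the pairing of the type-A invariant of $W_0$, which takes values in the unfolded spectrum $\underline{\mathrm{swf}}^A(M)$, with the type-R invariant of $W_1$, which takes values in its dual.*

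When $M$ is $S^3$, or $S^1\times S^2$ with its torsion spin$^c$ structure, the unfolded spectrum is a sphere [KLS1].

*Remark 1.3.* The theorem is written in [KLS2] for the circle action, and we use its spin form. For this one takes spin connections as base connections and the $j$-invariant auxiliary data of [KLS1]. The homotopies in the proof are built from the flow, the Seiberg–Witten map and real linear gauge and boundary conditions, so they commute with $j$. The Conley theory of [KLS2, Section 3] applies to any compact Lie group.

We write $\doteq$ for equality up to equivalences of the sphere factors. Recall that $BF(S^4)\doteq 1$ and $BF(S^2\times S^2)\doteq a$ (see for instance [JLin]).

**Proposition 1.4.** *We have $BF(W\#W')\doteq BF(W)\wedge BF(W')$. If $W_\gamma$ is obtained by spin surgery on a loop $\gamma\subset W$, then $BF(W_\gamma)\doteq a\wedge BF(W)$.*

*Proof.* Cutting $S^4$ along its equator shows that $BF(B^4)$ is an equivalence. So removing a ball does not affect the invariant, and the first formula is Theorem 1.2 for $M=S^3$.

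For the second, let $W_0$ be the complement of a tubular neighborhood of $\gamma$. Since $H^1(W_0;\mathbb R)=0$, Theorem 1.2 applies to both caps $S^1\times D^3$ and $D^2\times S^2$. Their invariants are maps $\chi_1$ and $\chi_2$ from $\underline{\mathrm{swf}}^A(S^1\times S^2)$ to spheres, and they do not depend on $W$.

Let $\psi$ be the invariant of the complement of a loop in $S^4$. Then $\chi_1\psi\doteq1$ and $\chi_2\psi\doteq a$. As the unfolded spectrum is a sphere, $\psi$ and $\chi_1$ are equivalences. Hence $\chi_2\doteq a\chi_1$, and we conclude by composing with the invariant of $W_0$. ∎

## Chapter 2. Product cobordisms and Heegaard splittings

We now turn a Heegaard splitting into a relation on $X\wedge X$.

### 2.1. The product cobordism

The following statement is expected, and is related to the exact triangle of Sasahira and Stoffregen quoted in [DSS]. We include a proof for lack of a published reference. The letter $\mathbf D$ denotes Spanier–Whitehead duality.

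**Proposition 2.1.** *The map $\mathbf DX(-Y)\to X(Y)$ adjoint to $BF([0,1]\times Y)$ is an equivalence.*

*Proof.* It suffices to check this on integral homology.

*Step 1: change of gauge.* Write a one-form on the cylinder as $b+d\xi+\alpha\,dt$, where $b(t)$ is coclosed, $\xi(t)$ has mean zero, and $d$ is the differential of $Y$. The slice conditions read
$$\dot\alpha=\Delta\xi,\qquad\xi(0)=\xi(1)=0,\qquad\textstyle\int_Y\alpha=0 .$$
So $\mathcal C$ is the sum of the space of paths $x=(b,\phi)$ in $V$ and the space of pairs $w=(\xi,\alpha)$, and $r$ vanishes on the second summand. Likewise $\mathcal U$ is the sum of the paths in $V$ and the paths of exact one-forms. The Hodge projections of $Y$ commute with $\partial_t$ and $\Delta$, so these splittings are bounded in the Sobolev norms.

We have $L(x,w)=(\dot x+lx,\ L_1w)$, where $L_1w=d(\dot\xi-\alpha)$. The operator $L_1$ is Fredholm, being a summand of $(L,\Pi^\mu r)$. On the eigenspace of $\Delta$ with eigenvalue $\nu>0$, solving $L_1w=\eta$ is a Dirichlet problem for $\partial_t^2-\nu$, which has a unique solution. Hence $L_1$ is invertible.

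For $s\in[0,1]$ put
$$F_s(x,w)=\Big(\dot x+(l+c)x+\big(0,\ (\alpha-s\zeta(\phi))\phi+\rho(d\xi)\phi\big),\ \ L_1w+s\,d\zeta(\phi)\Big).$$
Then $F_1$ is the Seiberg–Witten map, and (i) holds for all $s$.

At a zero of $F_s$ the second component gives $\alpha-s\zeta(\phi)=\dot\xi$. The first then says that $(b,e^\xi\phi)$ is a trajectory, and it has the same endpoints as $x$. In the situation of (ii) it is part of a bounded complete trajectory, so it is controlled by (C). Since $\zeta(\phi)=\zeta(e^\xi\phi)$, this bounds $w=-sL_1^{-1}d\zeta(\phi)$, and then $\phi$. Thus (ii) holds uniformly in $s$.

The zeros of $F_0$ have $w=0$, so we may next scale the term $\alpha\phi+\rho(d\xi)\phi$ to zero without changing them. The invertible factor $L_1$ contributes only a suspension. We are left with the map $x\mapsto\dot x+(l+c)x$ on paths in $V$.

*Step 2: stopping the flow.* Let $U$ be the space of polynomial paths of degree at most $m$ in $V^\mu$. Then $U'$ consists of the paths in $V^\mu$ with $\dot x+lx\in U$. Indeed, every other mode solves a homogeneous equation and vanishes at one end. For $\theta\in[0,1]$ consider
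$$U'_\theta=\{x:[0,1]\to V^\mu\mid\dot x+\theta lx\in U\},\qquad F^\theta(x)=\dot x+\theta\big(lx+\mathrm{pr}_Uc(x)\big).$$
The spaces $U'_\theta$ form a vector bundle with fiber $U\oplus V^\mu$.

By (C), we may take $R'$ larger than the norms of all paths $t\mapsto y(\theta t)$, where $y$ is a complete approximate trajectory in $B(2R)$. Take $R$ so large that paths of norm at most $R'$ stay in $B(R)$, and then fix $\mu$ large.

We claim that for $m$ and $1/\varepsilon$ large, the pairs defined by the $F^\theta$ are admissible, uniformly in $\theta$. Consider a sequence with $m_i\to\infty$, $\theta_i\to\theta$, $\|x_i\|\le R'$ and $F^{\theta_i}(x_i)\to0$. Suppose that the backward orbit of $x_i(0)$ and the forward orbit of $x_i(1)$ stay in $B(2R)$.

A subsequence converges in $L^2_{k-1/2}$, and then in $L^2_{k+1/2}$ by the equation. The limit solves $\dot x+\theta(l+p^\mu c)x=0$. After reparametrization it forms, with the two limiting half-orbits, a complete approximate trajectory in $B(2R)$. By (C) and the choice of $R'$, for large $i$ we have $\|x_i\|<R'$ and the half-orbits avoid $\partial B(2R)$. This proves the claim.

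*Step 3: duality.* The map $F^0(x)=\dot x$ is a linear surjection onto $U$. Its zeros of norm at most $R'$ are the constant paths in a ball $E\subset V^\mu$, whose interior contains the invariant set. So the homology class of $BF$ is the image of $[E,\partial E]$ under the diagonal $\delta:V^\mu\to V^\mu\times V^\mu$. Here the first factor carries the reversed flow.

Choose a manifold isolating block $N\subset\operatorname{int}E$, with entrance set $N^+$ and exit set $N^-$. The pair $(\delta E,\delta(E\setminus\operatorname{int}N))$ is admissible, and it contains both $(\delta E,\delta\partial E)$ and $(\delta N,\delta\partial N)$. Our class is therefore the image of $[N,\partial N]$ under the diagonal
$$N/\partial N\to N/N^+\wedge N/N^- .$$
Slant product with it is the Poincaré–Lefschetz isomorphism $H^*(N,N^+)\to H_{\dim N-*}(N,N^-)$. ∎

### 2.2. Exchanging two copies

Let $\mathrm{sw}$ denote the exchange of the factors of $X\wedge X$.

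**Definition 2.2.** A spectrum $X$ with $G$-action is *$n$-symmetric* if there are self-equivalences $\alpha,\beta$ of $X$ and $u$ of $S^{n\tilde{\mathbb R}}$ such that
$$\big(u\wedge(\mathrm{sw}\circ(\alpha\wedge\beta))\big)\circ(a^n\wedge\mathrm{id}_{X\wedge X})=a^n\wedge\mathrm{id}_{X\wedge X}.$$

An $n$-symmetric spectrum is $n'$-symmetric for all $n'\ge n$. A smash product of two $n$-symmetric spectra is $n$-symmetric, as one sees by applying the two relations in succession.

**Proposition 2.3.** *If $Y$ has a Heegaard splitting of genus $g$, then $X(Y,\mathfrak s)$ is $g$-symmetric.*

*Proof.* Let $h:Y\to[0,3]$ be a self-indexing Morse function with $1,g,g,1$ critical points of indices $0,1,2,3$. On the spin five-manifold
$$Y\times\{z\in\mathbb C:|\operatorname{Im}z^2|\le1\}$$
consider the proper function $f(y,z)=h(y)-\operatorname{Re}z^2$. Its restriction to the boundary is a submersion. Its critical points are the points $(y,0)$ with $y$ critical for $h$, and the index is raised by one.

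Each regular level $W_t=f^{-1}(t)$ is a compact spin four-manifold with one boundary component over each quadrant. For a suitable orientation, those over quadrants I and III are copies of $(Y,\mathfrak s)$, and those over II and IV are copies of $(-Y,\mathfrak s)$.

For $t<0$ the level consists of two cylinders, distinguished by the sign of $\operatorname{Re}z$. They join I to IV and III to II. For $t>3$ it consists of two cylinders distinguished by the sign of $\operatorname{Im}z$. They join I to II and III to IV.

By Morse theory for $f$ and for $-f$, the level $W_{3/2}$ is obtained from either pair of cylinders by a connected sum followed by $g$ spin surgeries on loops. None of these operations increases $b_1$. Computing $BF(W_{3/2})$ in both ways with Proposition 1.4 and taking adjoints, we get
$$a^g\wedge e_1\wedge e_2\doteq a^g\wedge\big(\mathrm{sw}\circ(e_3\wedge e_4)\big).$$
Here the $e_i:\mathbf DX(-Y)\to X(Y)$ are the maps of the four cylinders, including the identifications of their ends. They are equivalences by Proposition 2.1. Precomposing with $(e_1\wedge e_2)^{-1}$ gives the result. ∎

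*Remark 2.4.* The manifold $W_{3/2}$ is the double cover of $Y\times[-1,1]$ branched along the Heegaard surface. Such partial exchanges are familiar in physics from the replica trick.

## Chapter 3. Floer homology of clasped links

The examples are surgeries on links of unknots clasped along a graph with many cycles. We compute with a lattice complex, following Némethi [Nem] and Ozsváth, Stipsicz and Szabó [OSS], who treat trees.

### 3.1. The lattice complex

Let $I$ be a finite set. A *cell* is a cube $c=z+[0,1]^S$ with $z\in\mathbb Z^I$ and $S\subset I$. Given $w:\mathbb Z^I\to\mathbb Z$, the *weight* $w(c)$ is the maximum of $w$ on the vertices of $c$. Define
$$\widehat C(w)=\prod_c\mathbb F\,c,\qquad\deg c=\dim c-2w(c),$$
where $\partial c$ is the sum of the facets of $c$ which have the same weight as $c$.

Let $\Lambda$ be a nonsingular symmetric integer matrix indexed by $I$, with even diagonal and with the other entries in $\{0,\pm1\}$. Its non-zero off-diagonal entries define a graph, which we embed in $S^3$. Place a small unknot $L_k$ at each vertex, and make a clasp of sign $\Lambda_{jk}$ along each edge. Then $L_k$ bounds a disk which meets each other component $L_j$ in $|\Lambda_{jk}|$ points.

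Let $Y_\Lambda$ be the surgery with framing matrix $\Lambda$. For $c=z+[0,1]^S$ and $k\in S$, let $d_k(c)$ be the number of neighbors of $k$ in $S$, and put
$$w(z)=-\tfrac12z^T\Lambda z,\qquad s_k(c)=\big(\Lambda(z+\tfrac12\mathbf 1_S)\big)_k\in\mathbb Z+\tfrac12d_k(c).$$
Write $L_S$ for the sublink indexed by $S$. Let $A(c)$ be its generalized Floer complex, that is, the subcomplex of $CF^-(S^3)$ in Alexander filtration at most $s(c)$.

**Theorem 3.1** ([MO]). *There is a self-conjugate spin$^c$ structure $\mathfrak s$ on $Y_\Lambda$ such that the completed group $HF^-(Y_\Lambda,\mathfrak s)$, as a relatively graded $\mathbb F[[U]]$-module, is the homology of a complex $\prod_cA(c)$. The differential maps $A(c)$ to itself and to the complexes of the faces of $c$.*

*The component to the lower facet in direction $k$ is the inclusion which forgets the $k$th filtration, followed by a homotopy equivalence. The component to the upper facet is the same map for the reversed orientation of $L_k$ and the level $-s_k(c)$.*

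In the notation of [MO], the cell $c$ corresponds to $M=L_{I\setminus S}$ and $\mathbf s=\Lambda(z+\frac12\mathbf 1_I)$. The class of $\mathbf s$ is invariant under $\mathbf s\mapsto-\mathbf s$, which is why $\mathfrak s$ is self-conjugate. It is therefore induced by a spin structure.

Call a direction $k\in S$ *monotone* for $c$ if $|s_k(c)|\ge d_k(c)/2$.

**Proposition 3.2.** *If every cell of positive dimension has a monotone direction, there is a spectral sequence from $H_*(\widehat C(w))$ to $\widehat{HF}(Y_\Lambda,\mathfrak s)$ which respects the relative grading.*

*Proof.* We claim that, after an overall shift, $H_*(A(c))\cong\mathbb F[[U]]$ with generator in degree $\deg c$.

For a vertex the group is $HF^-(S^3)$. The edge from $z$ to $z+e_k$ carries the complex of an unknot at level $s=w(z)-w(z+e_k)$. Its two face maps are $U^{\max(0,-s)}$ and $U^{\max(0,s)}$. So the degrees of the generators at the vertices are $-2w(z)$, up to a common constant.

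Now proceed by induction on the dimension. Let $k$ be monotone for $c$, say $s_k(c)\ge d_k(c)/2$; the other case is symmetric. For each vertex $z'$ of the lower facet $c'$ we have
$$w(z')-w(z'+e_k)\ge s_k(c)-d_k(c)/2\ge0,$$
so $w(c)=w(c')$.

The disk bounded by $L_k$ meets the rest of $L_S$ in $d_k(c)$ points. By [OS2], together with the formula for split unknotted components, $\widehat{HFL}(L_S)$ vanishes where the $k$th Alexander grading exceeds $d_k(c)/2$.

Filter the cokernel of the inclusion in Theorem 3.1 by the Alexander gradings and the powers of the variables. The graded pieces are link Floer complexes whose $k$th grading exceeds $s_k(c)$, so they are acyclic. Thus $A(c)\to A(c')$ is a quasi-isomorphism, and the claim follows.

Every facet map becomes an isomorphism when $U$ is inverted, so by degrees it equals $U^{w(c)-w(c')}$. Set one variable equal to zero and filter by the dimension of the cells. This filtration is finite, and its first page is $\widehat C(w)$. ∎

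### 3.2. Some computations

Fix $\ell\ge2$, and set $p=\ell+2$ and $q=2\ell+2$. Consider the complete bipartite graph on $J=P\sqcup Q$, where $|P|=p$ and $|Q|=q$. Number its edges by $\nu(e)=0,\dots,pq-1$, and put
$$r=2^{pq},\qquad r_e=r+2^{\nu(e)}.$$
Our link has the following components:

- for each $i\in J$, a component with framing $0$ and lattice coordinate $x_i$;
- for each edge $e=(i,j)\in P\times Q$, a component with framing $2r_e$ and coordinate $y_e$, where $\Lambda_{ei}=1$ and $\Lambda_{ej}=-1$;
- for each $i\in J$, a set of $3q$ *leaves* with framing $-2r$, each clasped positively to $i$.

Completing the squares in the last two kinds of variables turns $w$ into
$$\sum_e\frac{(x_i-x_j)^2}{4r_e}-3q\sum_i\frac{x_i^2}{4r}.$$
This is negative definite, because $\sum_e(x_i-x_j)^2\le2q\sum_ix_i^2$. So $\Lambda$ is nonsingular.

**Lemma 3.3.** *Every cell of positive dimension has a monotone direction.*

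*Proof.* A direction with $d_k(c)\le1$ is monotone, since $s_k(c)\in\mathbb Z+d_k(c)/2$. If there is no such direction, $S$ contains a cycle. Each edge component $e$ on this cycle has $d_e(c)=2$ and
$$s_e(c)=r_e(2y_e+1)+x_i-x_j .$$
If none of them is monotone, all these integers vanish. Summing with signs around the cycle gives $\sum\pm r_e(2y_e+1)=0$. This is impossible, as the terms have distinct $2$-adic valuations. ∎

For a positive integer $\rho$, let $h_\rho(t)=\max_{y\in\mathbb Z}(yt-\rho y^2)$. This function is even and convex. It equals $\max(0,|t|-\rho)$ for $|t|\le3\rho$, and for integers $t\ge0$ it satisfies
$$h_\rho(t+1)-h_\rho(t)=\lfloor(t+\rho)/2\rho\rfloor .$$
On $\mathbb Z^J$ define
$$\Phi(x)=\sum_{e=(i,j)}h_{r_e}(x_i-x_j)-3q\sum_ih_r(x_i).$$

**Lemma 3.4.** *Up to a shift in degree, $\widehat C(w)$ and $\widehat C(\Phi)$ have the same homology.*

*Proof.* We eliminate one variable $y$ at a time. For a cell $c$ in the remaining variables, let $\varphi_c(y)$ be the weight of $c\times\{y\}$. If we filter by $\dim c$, the associated graded complex is the product of the one-dimensional complexes $\widehat C(\varphi_c)$.

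A leaf variable enters through the term $ry^2-yx_i$. Let $w'$ be the minimum of the weight function over $y$, which replaces this term by $-h_r(x_i)$. The range of $x_i$ on $c$ lies in an interval $[r(2y_0-1),r(2y_0+1)]$. Hence $y_0$ is a minimizer for all vertices of $c$ simultaneously, and $\min\varphi_c=w'(c)$.

The function $\varphi_c$ is strictly convex and proper. So $\widehat C(\varphi_c)$ has homology $\mathbb F$, generated by any minimizing vertex. Send $c\times\{y\}$ to $c$ when $y$ minimizes $\varphi_c$, and send all other cells to zero. This is the weight preserving part of the cellular projection, so it is a chain map. It is a quasi-isomorphism on the associated graded complexes, hence a quasi-isomorphism.

An edge variable enters through $-r_ey^2-y(x_i-x_j)$. This time let $w'$ be the maximum over $y$, which replaces the term by $h_{r_e}(x_i-x_j)$. Clearly $\max\varphi_c=w'(c)$.

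On $c$ the quantity $x_i-x_j$ varies by at most $2$, so the second differences of $\varphi_c$ are at most $2-2r_e<0$. Hence $\widehat C(\varphi_c)$ has homology $\mathbb F$, generated by the sum of the edges of maximal weight. Send $c$ to the part of weight $w'(c)$ of the locally finite chain $c\times\mathbb R$. This is a chain map, and it is a quasi-isomorphism for the same reason. ∎

The cells whose interiors lie in an open box with integer vertices span a quotient complex of $\widehat C(\Phi)$.

**Lemma 3.5.** *The projection of $\widehat C(\Phi)$ to the complex of the box $(-r,r)^J$ is a quasi-isomorphism.*

*Proof.* Let $t\ge r$, and put $m=\lfloor(t+r)/2r\rfloor\ge1$. Suppose that $x_i=t$ and that $|x_j|\le t+1$ for all $j$. When $x_i$ increases by one, each of the at most $q$ edge terms containing it increases by at most
$$\lfloor(2t+1+r_e)/2r_e\rfloor\le\lfloor(2t+1+r)/2r\rfloor\le2m+1\le3m .$$
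The last term of $\Phi$ decreases by $3qm$. So $\Phi$ does not increase, and the same holds when $x_i$ passes from $-t$ to $-t-1$.

Enlarge $(-t,t)^J$ to $(-t-1,t+1)^J$ one side at a time. Each step adds pairs of cells $\{t\}\times c$ and $[t,t+1]\times c$, or their mirror images. By the estimate, the two cells of a pair have equal weight. The added subcomplex is thus the cone of an isomorphism.

It follows that $\widehat C(\Phi)$ is the inverse limit of a tower of surjective quasi-isomorphisms of finite complexes, beginning with the complex of $(-r,r)^J$. ∎

**Proposition 3.6.** *After a shift, $\widehat{HF}(Y_\Lambda,\mathfrak s)$ is one-dimensional in degrees $p$ and $q$, and vanishes in all other degrees greater than $2$. In particular $\operatorname{gap}(Y_\Lambda,\mathfrak s)\ge\ell$.*

*Proof.* On $[-r,r]^J$ we have
$$\Phi(x)=\sum_e\max(0,|x_i-x_j|-r_e).$$
Since $r_e\ge r$, moving a coordinate towards $0$ does not increase $\Phi$.

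Let $D$ be the complex with a generator $0$ in dimension zero and generators $+,-$ in dimension one, each having the first as boundary. It is homotopy equivalent to the cellular complex of $([-r,r],\{\pm r\})$ by the following maps.

- In one direction, all vertices go to the generator $0$, the two extreme edges go to $\pm$, and the other edges are killed.
- In the other, $0$ goes to the origin and $\pm$ goes to the path from $0$ to $\pm r$.
- The homotopy sends a vertex $t$ to the path from $0$ to $t$.

Give $\epsilon\in\{0,+,-\}^J$ the weight $\Phi(r\epsilon)$. None of these maps, applied in any coordinate, increases weights. So the complex of the box is homotopy equivalent to the associated graded complex of $D^{\otimes J}$.

The weight of $\epsilon$ is the sum of the numbers $2r-r_e\ge r/2$ over the edges whose ends have opposite signs. Generators of positive weight therefore have degree at most $p+q-r\le2$.

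In weight zero, consider the subcomplex $D^{\otimes P}+D^{\otimes Q}$ of sign vectors supported in $P$ or in $Q$. The two summands have homology $\mathbb F$ in degrees $p$ and $q$ respectively, and they meet in a single generator of degree zero. So the subcomplex has homology $\mathbb F$ in each of the degrees $p$, $q$ and $1$.

The remaining vectors of weight zero have support meeting both $P$ and $Q$, and all their signs agree. Hence the quotient consists of two copies of the tensor product of the chain complexes of two simplices, shifted up by two. Its homology lies in degree $2$.

The statement thus holds for $H_*(\widehat C(w))$. The classes in degrees $p$ and $q$ have no neighbors in adjacent degrees, so they survive the spectral sequence of Proposition 3.2. ∎

*Remark 3.7.* The weight zero part is the augmented chain complex of a box complex, of the kind going back to Lovász [Lov], for the disjoint union of two complete graphs.

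### 3.3. Large surgeries

The manifolds $Y_\Lambda$ have large first homology. The next lemma lets us simplify it.

**Lemma 3.8.** *Let $K$ be a framed knot in a spin rational homology sphere $(Y,\mathfrak s)$. For all large $m$ of the appropriate parity, the surgery $Y_m$ has a spin structure $\mathfrak t$ with $\widehat{HF}(Y_m,\mathfrak t)\cong\widehat{HF}(Y,\mathfrak s)$ as relatively graded vector spaces.*

*Proof.* Let $W$ be the reversed two-handle cobordism from $Y_m$ to $Y$, which is negative definite for large $m$. Choose the parity of $m$ so that $\mathfrak s$ extends to a spin structure $\mathfrak z_0$ on $W$, and let $\mathfrak t$ be its restriction to $Y_m$.

The spin$^c$ extensions of $\mathfrak t$ are $\mathfrak z_k=\mathfrak z_0+k\,PD[F]$, where $F$ is the core of the handle. The map induced by $\mathfrak z_k$ has degree $\frac14-k^2\rho$, where $\rho-m$ is independent of $m$.

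By [OS3, Theorem 4.1], for large $m$ the complex $CF^+(Y_m,\mathfrak t)$ is one of the complexes $A^+_\xi$ of the knot. Under this identification the standard maps $v_\xi$ and $h_\xi$ are those induced by two consecutive $\mathfrak z_k$.

For all but finitely many $\xi$, one of $v_\xi$ and $h_\xi$ is a quasi-isomorphism. For each exceptional $\xi$ the difference of their degrees is independent of $m$, whereas consecutive $\mathfrak z_k$ give degrees differing by at least $\rho$. So for large $m$ our $\xi$ is not exceptional, and some $\mathfrak z_k$ induces an isomorphism. Then
$$d(Y,\mathfrak z_k|_Y)=d(Y_m,\mathfrak t)+\tfrac14-k^2\rho\le d(Y,\mathfrak s)-k^2\rho,$$
where the inequality is that of [OS1] for $\mathfrak z_0$. Since $Y$ has finitely many correction terms, $k=0$ for large $m$.

Thus $HF^+(Y_m,\mathfrak t)\cong HF^+(Y,\mathfrak s)$ as relatively graded $\mathbb F[U]$-modules, and the statement follows. ∎

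## Chapter 4. The gap and Heegaard genus

It remains to show that two distant odd clusters obstruct $n$-symmetry.

### 4.1. An Euler class in truncated K-theory

Let $n\ge2$ be even. Let $\mathbf k=\tau_{\le n}ku_{(2)}$ be the Postnikov truncation of $2$-local connective $K$-theory. It is a commutative ring spectrum with homotopy in degrees $0$ to $n$.

Let $Z=S^{2n+1}/G$, where $j$ acts on $\mathbb C^{n+1}$ by $i$. A spectrum with $G$-action defines a local system of spectra over $Z$.

**Lemma 4.1.** *The map $a^n:\mathbf k\to S^{n\tilde{\mathbb R}}\wedge\mathbf k$ is non-zero over $Z$.*

*Proof.* Let $\xi$ be the standard character of $G$, so that $2\tilde{\mathbb R}\cong\xi^2$. Under the Thom isomorphism, $a^n$ is the image of the Euler class $e\in ku_{(2)}^n(Z)$ of $n/2$ copies of $\xi^2$.

The fiber of $ku_{(2)}\to\mathbf k$ is $\Sigma^{n+2}ku_{(2)}$, and $ku_{(2)}^{2n+2}(Z)=0$ for dimensional reasons. So it suffices to show that $e\ne0$. Up to a unit, its image in
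$$K^0(Z)_{(2)}=\mathbb Z_{(2)}[\xi]/\big(\xi^4-1,(1-\xi)^{n+1}\big)$$
is $(1-\xi^2)^{n/2}$. Setting $\xi=i$ gives $2^{n/2}$, which is non-zero in $\mathbb Z_{(2)}[i]/(1-i)^{n+1}$. ∎

**Proposition 4.2.** *Let $X$ be a finite spectrum with $G$-action which is $n$-symmetric, with $n\ge2$ even. If $\ell\ge2n+1$, then $H_*(X;\mathbb F)$ has at most one odd $\ell$-cluster.*

*Proof.* We work with local systems of $\mathbf k$-modules over $Z$, and put $A=\mathbf k\wedge X$. The $2$-localization of the underlying spectrum of $X$ has a cell structure with $\dim H_i(X;\mathbb F)$ cells of dimension $i$. We first show that $A$ splits according to the clusters.

Suppose that there are no cells of dimension strictly between $t$ and $t+\ell$, and let $X'$ be the $t$-skeleton. The module $\mathbf k\wedge X'$ has homotopy in degrees at most $t+n$, while $\mathbf k\wedge X/X'$ has homotopy in degrees at least $t+\ell\ge t+n+2$. So the attaching map vanishes, and the fiber of $A$ is the sum of these two modules.

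These modules are therefore the fibers of the Postnikov truncations $A'=\tau_{\le t+n}A$ and $A''=\tau_{\ge t+\ell}A$, which are again local systems. The connecting map $A'\to\Sigma A''$ is a section of $\operatorname{Hom}_{\mathbf k}(A',\Sigma A'')$. The fiber of this system has homotopy only in degrees at least $\ell+1$, which exceeds $\dim Z$. So the section is null, and $A\simeq A'\oplus A''$.

Iterating, we obtain one summand of $A$ for each $\ell$-cluster. Its fiber is built from one $\mathbf k$-cell for each cell of the cluster.

Suppose that two clusters are odd. Let $S$ and $S'$ be their summands, with $S'$ in higher degrees. Every map $S'\to S$ is null, since the homotopy of $S'$ lies strictly above that of $S$.

Put $T=S'\otimes_{\mathbf k}S$, a retract of $A\otimes_{\mathbf k}A$. The component of $\mathrm{sw}\circ(\alpha\wedge\beta)$ from $T$ to $T$ has as a tensor factor the component of $\alpha$ from $S'$ to $S$, so it is null. The relation in Definition 2.2 now gives $a^n\wedge\mathrm{id}_T=0$.

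The system $T$ is dualizable, as its fiber is a finite $\mathbf k$-module. Taking the trace yields $a^n\circ\chi=0$, where $\chi:\mathbf k\to\mathbf k$ is the trace of $\mathrm{id}_T$. On a fiber, $\chi$ is the Euler characteristic of $T$. This is odd, so $\chi$ is an equivalence. Hence $a^n=0$, contradicting Lemma 4.1. ∎

### 4.2. Genus and volume

*Proof of Theorem A.* The case $Y=S^3$ is clear. Otherwise let $Y_1,\dots,Y_m$ be the prime summands of $Y$, and let $n$ be the even element of $\{g,g+1\}$. By Proposition 2.3 and the observations after Definition 2.2, the spectrum $\bigwedge_iX(Y_i,\mathfrak s|_{Y_i})$ is $n$-symmetric. By Theorem 1.1 and the Künneth formula, its homology is $\widehat{HF}(Y,\mathfrak s)$. Proposition 4.2 gives
$$\operatorname{gap}(Y,\mathfrak s)\le2n\le2g+2 .$$

By the theorem of Jørgensen and Thurston (see [KR]), a closed hyperbolic $Y$ is a Dehn filling of a compact manifold triangulated by at most $C_0\operatorname{vol}(Y)$ tetrahedra, with $C_0$ universal. The Heegaard genus of that manifold is at most a universal multiple of the number of tetrahedra, and filling does not increase the genus. The second inequality therefore follows from the first. ∎

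*Proof of Theorem B.* We may assume $\ell\ge2$. Start from the manifold of Proposition 3.6. It suffices to show the following: if $H_1(Y)$ is generated by $N$ elements, then some hyperbolic spin rational homology sphere has the same gap as $(Y,\mathfrak s)$ and has first homology generated by $\max(N-1,1)$ elements.

Choose a class in $H_1(Y)$ which is non-zero modulo every prime dividing $|H_1(Y)|$. By Myers [Mye] it is represented by a hyperbolic knot $K$. By Lemma 3.8 and Thurston's Dehn filling theorem, a suitable large surgery $Y'$ on $K$ is hyperbolic and has a spin structure with the same gap.

If $B$ is the matrix of a surgery presentation of $Y$, then $H_1(Y')$ is presented by
$$\begin{pmatrix}B&v\\ v^T&*\end{pmatrix},$$
where $v$ represents $[K]$. Modulo a prime dividing $\det B$, the vector $v$ is not in the image of the symmetric matrix $B$. So the rank rises by two and the corank drops by one. Modulo any other prime, the corank is at most one. Hence $H_1(Y')$ is generated by $\max(N-1,1)$ elements. ∎
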